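\documentclass[12pt]{article}

\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{{\cal E}}
\def\ZZ{{\cal Z}}
\def\a{\alpha}
\def\e{\varepsilon}
\def\la{\lambda}
\def\th{\theta}
\def\La{\Lambda}
\def\1{{\bf 1}}
\def\re{{\rm Re}\,}
\def\im{{\rm Im}\,}
\def\vs{\vskip2mm}
\def\pf{\noindent{\it Proof.}\ }

\begin{document}

\begin{center}
{\bf Zero sets of random walks and L\'evy processes\\ are those of one-sided processes}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vskip6mm
\noindent{\it running head}: Zero sets of random walks and L\'evy processes

\vs
\noindent{\it key words}: return probabilities; killed random walk; left-continuous walk; inverse local time; branching mechanism; occupation time; local limit theorem.

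\vskip4mm

\begin{abstract}
We determine all possible laws of the zero set of a random walk or of a real L\'evy process. For every non-constant random walk on $\R^d$ there is exactly one left-continuous walk on $\Z$ with non-positive mean and the same return probabilities. The hitting time of the origin from any point, and the transition probabilities of the walk killed on an interval, are positive mixtures of the first passage laws of this companion walk. Likewise the zero set of any real L\'evy process that is not compound Poisson has the law of the zero set of a process without negative jumps. The Laplace exponents of inverse local times are therefore exactly the functions $\psi'\circ\psi^{-1}$, where $\psi$ is a critical or subcritical branching mechanism of unbounded variation. We deduce the complete list of scaling limits for the time that a recurrent lattice walk spends in a finite set, with no assumption on the step law. We also show that, under the Darling--Kac condition alone, every scaling limit for the resolvent of a walk killed on an interval implies the corresponding local limit theorem.
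\end{abstract}

\section{Introduction}

Consider a random walk $S_n$, $n\geq 0$, on $\R^d$ with $S_0=0$, and put
$$S^x_n=x+S_n,\qquad u_n=P[S_n=0].$$
The only standing assumption is $u_1<1$; lattice walks are the main example. A walk on $\Z$ is {\it left-continuous} if none of its steps is less than $-1$.

Uchiyama \cite{U} finds the scaling limits of lattice bridges conditioned to avoid a finite set. His proofs depend on sharp estimates for hitting times and killed transition probabilities, derived for walks attracted to a stable law (see also \cite{Ust}). For general walks there are the ratio theorems of Kesten and Spitzer \cite{KS}. These do not tell which laws the return times can have, or which scaling limits can occur. We answer both questions. A clue is that the two kernels by which \cite{U} describes the crossing of the obstacle under finite variance are both mixtures of Brownian first passage densities. This turns out to reflect an exact identity, valid for every walk: the times at which it visits a point are distributed like those of a left-continuous walk. We prove this, prove the analogue for all real L\'evy processes, and draw the consequences for scaling limits.

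For gap diffusions the possible zero sets were determined by Knight \cite{Kn} and by Kotani and Watanabe \cite{KW}. We know of no earlier characterization for random walks or L\'evy processes. The stable case of our reduction is classical: the zero set of a strictly stable process of index $\a>1$ does not depend on its skewness \cite{St}, and hitting times of points have a positive stable factor (see \cite{YYY} for the symmetric case). Limit theorems for occupation times go back to Darling and Kac \cite{DK}; see \cite{MU} for invariance principles and \cite{KT} for semistable renewal chains. Our combinatorial tool is a two-sided version of Duchon's decomposition of generalized Dyck words into factor-free words \cite{Du}.

\section{Statements of results}

We begin with the exact identities and then turn to scaling limits. For a process $X$ in discrete or continuous time, $\ZZ(X)$ denotes the closure of $\{t\geq 0:X_t=0\}$. It is empty for a process started at $\infty$.

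\vs
{\bf Random walks.} Order $\R^d$ lexicographically. An {\it interval} is a set that contains every point lying between two of its points; single points and the empty set are included. As in \cite{U} write
$$\sigma^x_A=\inf\{n\geq1:S^x_n\in A\},\qquad p^n_A(x,y)=P[S^x_n=y,\ \sigma^x_A>n].$$
Put $\kappa_0=1$. For $k\geq1$ let $\kappa_k$ be the probability that $S_1,\ldots,S_k\geq0$, that $S_k=0$, and that no pair $1\leq i<j\leq k$ satisfies $S_i=S_j=\min_{i\leq l\leq j}S_l$. Put $\omega=\sum_{n\geq1}u_n/n$, which is always finite.

\begin{Thm}\label{thm1}
There is a left-continuous walk $\tilde S$, unique in law, such that $E\tilde S_1\leq0$ and
$$P[\tilde S_n=0]=P[S_n=0]\qquad\mbox{for all }n.$$
Its step law is
\begin{equation}\label{step}
P[\tilde S_1=k-1]=\kappa_k\,e^{(k-1)\omega},\qquad k=0,1,2,\ldots.
\end{equation}
For each $x\in\R^d$ there is a random variable $\xi_x\in\{0,1,\ldots,\infty\}$, independent of $\tilde S$ and with $\xi_0=0$, such that $\ZZ(S^x)$ and $\ZZ(\xi_x+\tilde S)$ have the same law.
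\end{Thm}

We call $\tilde S$ the {\it companion} of $S$. Below, $[s^n]$ extracts the coefficient of $s^n$.

\begin{Cor}\label{cor1}
Non-negative numbers $u_1,u_2,\ldots$ are the return probabilities of a non-constant random walk on some $\R^d$ if and only if $\sum u_n/n<\infty$ and
\begin{equation}\label{crit}
[s^n]\exp\Big\{-(n-1)\sum_{k\geq1}\frac{u_k}{k}s^k\Big\}\leq0\qquad\mbox{for all }n\geq2.
\end{equation}
\end{Cor}

The companion first hits $-k$ at time $n$ with probability $\frac kn P[\tilde S_n=-k]$. These laws also govern the killed walk.

\begin{Thm}\label{thm2}
For every interval $A$ and all $x,y\notin A$ there are constants $c_k\geq0$, independent of $n$, such that
\begin{equation}\label{mix}
p^{n-1}_A(x,y)=\sum_{k=1}^n c_k\,\frac kn\,P[\tilde S_n=-k],\qquad n\geq1.
\end{equation}
\end{Thm}

The idea of the proofs is as follows. Any path is obtained in exactly one way by inserting one-sided loops into a path that contains none. Applied to the loops themselves, this shows that their length is distributed like the size of a Galton--Watson tree. That size is a first passage time of a left-continuous walk.

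\vs
{\sc Remark 1.} (a) For the simple random walk on $\Z^2$ one finds $4^k\kappa_k=2,3,10,49$ for $k=2,4,6,8$.

(b) The proofs use only that the order is invariant under left translations. Thus Theorems \ref{thm1} and \ref{thm2} also hold on every countable left-orderable group.

(c) Formula (\ref{mix}) can fail if $A$ is not an interval. Take the simple random walk on $\Z$, $A=\{-1,1\}$ and $x=y=0$.

(d) The expression in (\ref{crit}) is known in enumeration. Up to a negative factor it counts factor-free words in two letters \cite{BGW}. Sums of the same form count weighted plane trees \cite{Ko} and polynomials with prescribed multipliers \cite{Su}.

\vskip4mm
{\bf L\'evy processes.} By a {\it branching mechanism} we mean a non-zero function
$$\psi(\la)=a\la+b\la^2+\int_0^\infty(e^{-\la r}-1+\la r)\,\Pi(dr),\qquad\la\geq0,$$
with $a,b\geq0$ and $\int(r\wedge r^2)\Pi(dr)<\infty$. Equivalently, $\psi(0)=0$ and $\psi'$ is a non-zero Bernstein function. Let $Y^\psi$ be the L\'evy process without negative jumps for which $E\exp(-\la Y^\psi_t)=e^{t\psi(\la)}$. Put
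$$\Phi=\psi^{-1},\qquad f_\psi=\psi'\circ\Phi=1/\Phi'.$$

\begin{Thm}\label{thm3}
Let $X$ be a real L\'evy process that is neither zero nor compound Poisson. There is a branching mechanism $\psi$ with the following property. For each $x\in\R$ there is a random variable $\xi_x\in[0,\infty]$, independent of $Y^\psi$ and with $\xi_0=0$, such that $\ZZ(x+X)$ and $\ZZ(\xi_x+Y^\psi)$ have the same law.
\end{Thm}

Compound Poisson processes are covered by Theorem \ref{thm1}, on running both walks with a Poisson clock. We say that a process as in Theorem \ref{thm3} {\it has a local time} if $0$ is regular for itself. The local time is normalized as an occupation density.

\begin{Cor}\label{cor2}
For $f:(0,\infty)\to(0,\infty)$ the following are equivalent.

{\rm (a)} $f$ is the Laplace exponent of the inverse local time at $0$ of a real L\'evy process that has a local time.

{\rm (b)} $f=f_\psi$ for a branching mechanism $\psi$ with $\psi'(\infty)=\infty$.

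{\rm (c)} $f$ is smooth and unbounded, and
\begin{equation}\label{ineq}
(-1)^{n-1}\Big(f(q)\frac d{dq}\Big)^nf(q)\geq0\qquad(q>0,\ n\geq1).
\end{equation}
The mechanism in {\rm (b)} is unique.
\end{Cor}

For $f(q)=q^\beta$ with $\beta>0$, condition (\ref{ineq}) reduces to the familiar restriction $\beta\leq1/2$.

\vskip4mm
{\bf Scaling limits.} Let $S$ be irreducible and recurrent on $\Z^d$, and let $A$ be a non-empty finite subset of $\Z^d$. Put
$$v(q)=\sum_{n\geq0}\frac{u_n}{(1+q)^{n+1}},\qquad
\La_N=\frac1{|A|\,v(1/N)}\sum_{n\geq0}\1(S_n\in A)\,\delta_{n/N}.$$
The function $f_\psi$ is a composition of Bernstein functions, so it is the exponent of a possibly killed subordinator $\zeta$. Let $\La^\psi(B)=\int_0^\infty\1(\zeta_l\in B)\,dl$. If $\psi'(\infty)=\infty$, this is the local time measure of $Y^\psi$ at $0$. Measures on $[0,\infty)$ carry the vague topology.

\begin{Thm}\label{thm4}
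{\rm (i)} Every sequence $N\to\infty$ has a subsequence along which $\La_N$ converges in law to $\La^\psi$, for some branching mechanism with $f_\psi(1)=1$.

{\rm (ii)} There is a single irreducible recurrent walk on $\Z$ for which every such $\La^\psi$ is a subsequential limit.
\end{Thm}

The Mittag-Leffler limits of \cite{DK} correspond to $\psi(\la)=c\la^\a$. For $1<\a\leq2$ they arise under the Darling--Kac condition:
\begin{equation}\label{DK}
u_0+\cdots+u_N\ \mbox{ is regularly varying with index }1-1/\a.
\end{equation}
Let $\mathfrak p_t$ be the density of $Y^\psi_t$ for $\psi(\la)=\la^\a$.

\begin{Thm}\label{thm5}
Let $1<\a\leq2$.

{\rm (i)} Condition {\rm (\ref{DK})} holds if and only if $\tilde S_1$ has mean zero and is in the domain of attraction of a stable law of index $\a$.

{\rm (ii)} Assume {\rm (\ref{DK})} and $\gcd\{n:u_n>0\}=1$. For arbitrary intervals $A_N$, points $x_N,y_N\notin A_N$ and constants $\gamma_N>0$ put
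$$a_N(n)=\gamma_N\,n\,p^{n-1}_{A_N}(x_N,y_N).$$
Suppose that $N^{-1}\sum_{n\geq1}e^{-qn/N}a_N(n)$ has a finite limit $\hat a(q)$ for each $q>0$. Then there is a measure $m$ on $[0,\infty)$ such that, locally uniformly in $t>0$,
$$a_N(\lfloor Nt\rfloor)\ \longrightarrow\ a(t):=\int\mathfrak p_t(-y)\,m(dy),$$
and $\hat a$ is the Laplace transform of $a$.
\end{Thm}

{\sc Remark 2.} (a) Condition (\ref{DK}) forces the walk itself into a stable domain of attraction in the symmetric case \cite{K68} and in the one-sided case \cite{BH}. In general this is false, even along subsequences (see the Appendix). Part (i) is the statement that holds for all walks.

(b) The hypothesis of (ii) is met whenever the rescaled killed resolvents converge, because convergent Laplace transforms have convergent derivatives. Since $\gamma_N$ is arbitrary, (ii) also applies to rare events such as the crossing of the obstacle in \cite{U}.

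(c) Let $\rho_t(r)$ be the density of the Brownian passage time to $r$. The crossing kernels of \cite{U} under finite variance are $\rho_t(x+|y|)$ and a mixture of time convolutions of two killed Brownian kernels. Each killed kernel equals $\int_{|x-z|}^{x+z}\rho_t(r)dr$, so both crossing kernels are mixtures of the $\rho_t(r)$, as (ii) requires.

\vs
Section 3 lists the known facts that we need and proves three lemmas. Theorems \ref{thm1} and \ref{thm2} are proved in Section 4.1, and Theorems \ref{thm3}, \ref{thm4} and \ref{thm5} in Sections 4.2, 4.3 and 4.4.

\section{Preliminary results}

{\bf P0} \cite[Section 17]{S}. {\it Put $\E(s)=\sum_{n\geq0}s^nP[S_n=0,\ S_j\geq0\mbox{ for }j\leq n]$. Then
$$\E(s)=\exp\sum_{n\geq1}\frac{u_n}ns^n,\qquad\E(1)=e^\omega<\infty.$$
In particular $\E$ does not change if the order is reversed.}

We recall the argument. One has $\E=1/(1-I)$, where $I(s)=\sum_{n\geq1}s^nP[S_n=0,\ S_j>0\mbox{ for }0<j<n]$. Suppose that $S_n=0$ and that the minimum of $S_0,\ldots,S_{n-1}$ is attained $k$ times. Then exactly $k$ of the $n$ cyclic shifts of the steps give a non-negative path. So this event has probability $(n/k)[s^n]I^k$, and summing over $k$ gives the formula. Finally $I(1)\leq1-P[S_1<0]$, while $I(1)=u_1<1$ if $P[S_1<0]=0$.

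\vs
{\bf P1} \cite[Section 6.1]{P}. {\it Let $\tilde S$ be a non-constant left-continuous walk and $\tau_k$ its hitting time of $-k$. Put $g(z)=Ez^{\tilde S_1+1}$ and $w(s)=E[s^{\tau_1};\tau_1<\infty]$. Then
$$w=s\,g(w),\qquad[s^n]w^k=P[\tau_k=n]=\frac knP[\tilde S_n=-k],$$
and $w(1)=1$ if and only if $E\tilde S_1\leq0$.}

\vs
{\bf P2} \cite[Section VII.1]{B}, \cite[Corollary 8.9]{Ky}. {\it For $y>0$ the hitting time of $-y$ by $Y^\psi$ has Laplace transform $e^{-y\Phi(q)}$. On the negative half line the $q$-resolvent of $Y^\psi$ has a density, whose value at $-y$ is $\Phi'(q)e^{-y\Phi(q)}$. The process has unbounded variation if $\psi'(\infty)=\infty$. Otherwise it has bounded variation and drift $-\psi'(\infty)$.}

\vs
{\bf P3} \cite{K69}, \cite{Br}; see \cite[Section 43]{Sa}, \cite[Sections II.5, V.1]{B} and, for the last assertion, \cite{BY}. {\it Let $X$ be as in Theorem \ref{thm3}, with $Ee^{i\th X_t}=e^{-t\Psi(\th)}$. Put $\ell_q(y)=E\exp(-q\inf\{t>0:X_t=y\})$ for $q>0$. Exactly one of the following cases occurs, and $X$ has a local time only in case {\rm (b)}.

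{\rm (a)} $\ell_q\equiv0$.

{\rm (b)} $X$ has unbounded variation and $\re(q+\Psi)^{-1}$ is integrable. Then the $q$-resolvent has a bounded continuous density $r_q$, one has $\ell_q=r_q/r_q(0)$, and
\begin{equation}\label{four}
r_q(y)+r_q(-y)=\frac1\pi\int\cos(\th y)\,\re\frac1{q+\Psi(\th)}\,d\th.
\end{equation}
The local time at $0$ is continuous. Its inverse has exponent $1/r_q(0)$ and closed range $\ZZ(X)$.

{\rm (c)} $X$ has bounded variation and drift $\delta\neq0$. Then $X_t/t\to\delta$ a.s.\ as $t\downarrow0$, and $\Psi(\th)/\th\to-i\delta$ as $|\th|\to\infty$. The occupation measure up to any time has a density, equal at almost every $y$ to $|\delta|^{-1}$ times the number of visits to $y$.}

\vskip4mm
Fix an interval $A$. Let $A^+$ and $A^-$ be the sets of points above and below $A$; if $A$ is empty take $A^+=\R^d$ and $A^-=\emptyset$. In the next two lemmas a {\it path} is a finite sequence $(z_0,\ldots,z_n)$, $n\geq0$, of points outside $A$. It is an {\it arch at} $z$ if $z_0=z_n=z$ and either
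$$z\in A^+\ \mbox{ and all }z_i\geq z,\qquad\mbox{or}\qquad z\in A^-\ \mbox{ and all }z_i\leq z.$$
Thus arches point away from $A$. A path is {\it reduced} if no segment $(z_i,\ldots,z_j)$ with $i<j$ is an arch.

Given a path $\gamma=(z_0,\ldots,z_k)$ and arches $e_i$ at $z_i$, let $\gamma[e_0,\ldots,e_k]$ be the path obtained by replacing each term $z_i$ by the sequence $e_i$. For excursions on one side the next lemma is in substance due to Duchon \cite{Du}.

\begin{lem}\label{lem1}
Every path can be written in exactly one way as $\gamma[e_0,\ldots,e_k]$ with $\gamma$ reduced.
\end{lem}

\pf Let $e_0$ be the longest initial segment that is an arch. Remove it, let $e_1$ be the longest initial arch of what remains, and so on. Let $z_i$ be the base point of $e_i$. Suppose that $(z_i,\ldots,z_j)$ is an arch with $i<j$. Its points lie on the same side of $A$, so $e_i,\ldots,e_j$ all point in the same direction as it does. Hence $(z_i,\ldots,z_j)[e_i,\ldots,e_j]$ is an arch, contrary to the choice of $e_i$. This proves existence.

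For uniqueness it suffices, by induction, to show that $e_0$ is the longest initial arch of $\gamma[e_0,\ldots,e_k]$ whenever $\gamma$ is reduced. Assume by symmetry that $z_0\in A^+$. A longer initial arch would end at a term of $e_j$ for some $j\geq1$, and then $z_1,\ldots,z_j\geq z_0$. In particular $z_j\in A^+$, so every term of $e_j$ is at least $z_j$. One of these terms equals $z_0$, whence $z_j=z_0$. Then $(z_0,\ldots,z_j)$ is an arch, a contradiction. \qed

\begin{lem}\label{lem2}
Let $x\notin A$ and let $\varphi\geq0$ be a bounded Borel function. For $0\leq s<1$,
$$\sum_{n\geq1}s^nE[\varphi(S^x_{n-1});\,\sigma^x_A\geq n]=\sum_{k\geq1}\pi_k\,(s\E(s))^k,$$
where $\pi_k=E[\varphi(S^x_{k-1});\ (S^x_0,\ldots,S^x_{k-1})\mbox{ is a reduced path}\,]$.
\end{lem}

\pf Decompose $(S^x_0,\ldots,S^x_{n-1})$ by Lemma \ref{lem1}. Fix the number $k$ of arches and their numbers of steps $n_1,\ldots,n_k$, so that $n=k+n_1+\cdots+n_k$. Condition on the $k-1$ steps between the arches. They must form a reduced path from $x$, and they determine the end point and the direction of every arch. The remaining blocks of steps are independent. By {\bf P0} the $i$-th block forms an arch with probability $[s^{n_i}]\E$, whatever its direction, and such an arch avoids $A$ automatically. Now sum over the $n_i$ and over $k$. \qed

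\vskip4mm
To pass to limits we describe one-sidedness by differential inequalities. Let $h\geq0$. A pair $(f,H)$ of functions on $(0,\infty)$ is said to be {\it of type} $h$ if $0<f<\infty$, $H\leq1$, both $1/f$ and $H$ are completely monotone, and
\begin{equation}\label{type}
(-D)^n(Df-hf)\geq0,\quad(-D)^nH\geq0\quad(n\geq0),\qquad\mbox{where }D=f(q)\frac d{dq}.
\end{equation}

\begin{lem}\label{lem3}
{\rm (i)} A smooth positive function $f$ satisfies {\rm (\ref{ineq})} if and only if $f=f_\psi$ for a branching mechanism $\psi$, which is then unique.

{\rm (ii)} If $(f,H)$ is of type $0$, then $f=f_\psi$ and $H(q)=Ee^{-\xi\Phi(q)}$ for a random variable $\xi\in[0,\infty]$.

{\rm (iii)} If pairs of types $h_k\to0$ converge pointwise to $(f,H)$ and $0<f<\infty$, then $(f,H)$ is of type $0$.
\end{lem}

\pf (i) The map $q\mapsto\int_1^qdr/f(r)$ sends $(0,\infty)$ onto an interval $(\la_-,\la_+)$. Its inverse $\chi$ is positive and satisfies $\chi'=f\circ\chi>0$ and $\chi^{(n+1)}=(D^nf)\circ\chi$. If $f=f_\psi$, then $\chi$ is a translate of $\psi$ and (\ref{ineq}) follows.

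Conversely assume (\ref{ineq}), so that $\chi''$ is non-negative and non-increasing. Then $\chi$ cannot blow up at a finite point, and $\la_+=\infty$. Suppose that $\la_-=-\infty$. If $\chi''$ is positive somewhere, then $\chi'$ is negative far to the left. If $\chi''\equiv0$, then $\chi$ is negative far to the left. Both are impossible, so $\la_-$ is finite. The function $\psi(\la)=\chi(\la+\la_-)$ vanishes at $0+$, its derivative is a Bernstein function, and $f=f_\psi$. It is unique because $\Phi(q)=\int_0^qdr/f(r)$.

(ii) We have $(H\circ\psi)^{(n)}=(D^nH)\circ\psi$. So $H\circ\psi$ is completely monotone and bounded by $1$, and Bernstein's theorem applies.

(iii) A finite pointwise limit of completely monotone functions is completely monotone, and all derivatives converge. Hence the inequalities (\ref{type}) pass to the limit. \qed

\section{Proofs of Theorems}

\subsection{Random walks}

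{\it Proof of Theorem \ref{thm1}.} Apply Lemma \ref{lem2} with $A=\{z:z<0\}$ and $\varphi=\1_{\{0\}}$, and integrate over $x\geq0$ with respect to the law of $S_1$. The left side becomes $\E(s)-1$, and $\pi_k$ becomes $\kappa_k$. Thus
\begin{equation}\label{fe}
\E(s)=\sum_{k\geq0}\kappa_k\,(s\E(s))^k.
\end{equation}
Put
$$w(s)=e^{-\omega}s\E(s),\qquad g(z)=\sum_{k\geq0}\kappa_ke^{(k-1)\omega}z^k.$$
Then (\ref{fe}) reads $w=sg(w)$. Since $w(1)=1$, monotone convergence gives $g(1)=1$. So (\ref{step}) defines a left-continuous walk $\tilde S$.

The equation $w=sg(w)$ determines the coefficients of $w$ recursively. By {\bf P1}, $w$ is therefore the generating function of $\tau_1$, and $E\tilde S_1\leq0$. A left-continuous walk first reaches $-1$ by a non-negative path from $0$ to $0$ followed by a step $-1$. Hence
\begin{equation}\label{last}
E[s^{\tau_1};\tau_1<\infty]=P[\tilde S_1=-1]\,s\,\tilde\E(s),
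\end{equation}
where $\tilde\E$ is the series of {\bf P0} for $\tilde S$. It follows that $\tilde\E=\E$, and {\bf P0} gives $P[\tilde S_n=0]=u_n$.

Conversely, take any left-continuous walk with non-positive mean and return probabilities $u_n$. By {\bf P0}, {\bf P1} and (\ref{last}), its first passage generating function is the multiple of $s\E(s)$ that equals $1$ at $s=1$. This is $w$, and the equation $w=sg(w)$ then determines its step law.

The sets $\ZZ(S)$ and $\ZZ(\tilde S)$ are renewal processes with the same renewal sequence, so they have the same law. For $x\neq0$ apply Lemma \ref{lem2} with $A=\{0\}$ and $\varphi(z)=P[S_1=-z]$. This gives
\begin{equation}\label{hit}
E\big[s^{\sigma^x_{\{0\}}}\big]=\sum_{k\geq1}\pi_ke^{k\omega}\,w(s)^k,\qquad0\leq s<1.
\end{equation}
Letting $s\uparrow1$ shows that $\sum\pi_ke^{k\omega}\leq1$. Let $P[\xi_x=k]=\pi_ke^{k\omega}$ for $k\geq1$, and put the remaining mass at $\infty$. By (\ref{hit}) and {\bf P1}, the first zeros of $S^x$ and of $\xi_x+\tilde S$ have the same law. The strong Markov property completes the proof. \qed

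\vs
{\it Proof of Theorem \ref{thm2}.} Take $\varphi=\1_{\{y\}}$ in Lemma \ref{lem2}, put $c_k=\pi_ke^{k\omega}$, and use the formula for $[s^n]w^k$ in {\bf P1}. \qed

\vs
{\it Proof of Corollary \ref{cor1}.} Given $(u_n)$, define $\E=\exp\sum u_ns^n/n$. There is a unique real sequence $(\kappa_k)$ for which (\ref{fe}) holds formally. It has $\kappa_0=1$ and $\kappa_1=u_1$, and by Lagrange inversion
$$\kappa_n=\frac1n[s^{n-1}]\,\E'\E^{-n}=-\frac1{n-1}[s^n]\,\E^{1-n}\qquad(n\geq2).$$
So (\ref{crit}) says that all $\kappa_n$ are non-negative, which proves necessity. The construction of $\tilde S$ used only (\ref{fe}), $\kappa_n\geq0$ and $\omega<\infty$, which proves sufficiency. \qed

\vskip4mm
For the remaining proofs put
$$v_x(q)=\sum_{n\geq0}\frac{P[S^x_n=0]}{(1+q)^{n+1}},\quad\ \tilde\psi(\la)=Ee^{-\la\tilde S_1}-1,\quad\ \tilde\Phi(q)=-\log w\Big(\frac1{1+q}\Big).$$
With $G(s)=\sum_{n\geq0}u_ns^n$ and $s=1/(1+q)$ we have $v(q)=v_0(q)=sG(s)$.

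\begin{lem}\label{lem4}
$\tilde\Phi$ is the inverse of $\tilde\psi$ on $[0,\infty)$, and $\tilde\Phi'=v$. For all $x$ and all $c,N>0$ the pair
$$f(q)=\frac c{v(q/N)},\qquad H(q)=\frac{v_x(q/N)}{v(q/N)}$$
is of type $c/N$.
\end{lem}

\pf The first claim restates $w=sg(w)$. By {\bf P0}, $sw'(s)/w(s)=G(s)$, and this gives $\tilde\Phi'=v$. The functions $v$ and $v_x/v$ are power series in $1/(1+q)$ with non-negative coefficients, hence completely monotone, and $v_x/v\leq1$.

Let first $c=N=1$. In the variable $\la=\tilde\Phi(q)$ we have $D=d/d\la$ and $f=\tilde\psi'(\la)$. By (\ref{hit}), $H=Ee^{-\la\xi_x}$. Moreover
\begin{equation}\label{cm}
Df-f=\tilde\psi''(\la)-\tilde\psi'(\la)=E\big[\tilde S_1(\tilde S_1+1)e^{-\la\tilde S_1}\big].
\end{equation}
This is completely monotone in $\la$, since the value $\tilde S_1=-1$ contributes nothing. So the pair is of type $1$. In general, the rescaling multiplies the operator $D$ by $c/N$, which turns type $1$ into type $c/N$. \qed

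\subsection{L\'evy processes}

In case (a) of {\bf P3} take $\psi(\la)=\la$, and $\xi_x=\infty$ for $x\neq0$.

In case (b) we shall prove, for every $x$, that
\begin{equation}\label{goal}
\big(1/r_q(0),\ r_q(-x)/r_q(0)\big),\ \mbox{ as a pair of functions of $q$, is of type }0.
\end{equation}
Assume this for the moment. Lemma \ref{lem3}(ii) gives $r_q(0)=\Phi'(q)$ and $\ell_q(-x)=Ee^{-\xi_x\Phi(q)}$, where $\psi$ does not depend on $x$. The local time is continuous, so $r_q(0)\to0$ as $q\to\infty$; that is, $\psi'(\infty)=\infty$.

By {\bf P2}, any $Y^\psi$ with $\psi'(\infty)=\infty$ belongs to case (b), and its inverse local time has exponent $f_\psi$. Hence $\ZZ(X)$ and $\ZZ(Y^\psi)$ have the same law. By {\bf P2} again, so do the first zeros of $x+X$ and $\xi_x+Y^\psi$. The strong Markov property now gives Theorem \ref{thm3} in case (b). The same facts and Lemma \ref{lem3}(i) give Corollary \ref{cor2}.

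\vskip4mm
{\bf 4.2.1.} {\it Proof of {\rm (\ref{goal})} when there is a Gaussian part.}
\vs

Write $X=\sigma W+Z$, where $\sigma>0$, $W$ is a standard Brownian motion and $Z$ is an independent L\'evy process. For $k\geq1$ let $h=k^{-2}$ and
$$\Psi_k(\th)=\sigma^2h^{-2}(1-\cos h\th)+kE\big[1-e^{i\th h\lfloor Z_{1/k}/h\rfloor}\big].$$
Then $\Psi_k\to\Psi$ pointwise, and $\re\Psi_k(\th)\geq2\sigma^2\th^2/\pi^2$ for $|\th|\leq\pi/h$. Also $\Psi_k(\th)=N(1-Ee^{i\th hS_1})$ for a walk $S$ on $\Z$ that depends on $k$, where $N=\sigma^2h^{-2}+k$. For this walk and $j=\lfloor x/h\rfloor$, Fourier inversion and dominated convergence give
$$\frac{v_j(q/N)}{Nh}=\frac1{2\pi}\int_{-\pi/h}^{\pi/h}\frac{e^{i\th jh}}{q+\Psi_k(\th)}\,d\th\ \longrightarrow\ \frac1{2\pi}\int\frac{e^{i\th x}}{q+\Psi(\th)}\,d\th=r_q(-x).$$
By Lemma \ref{lem4} with $c=Nh$, the pair in (\ref{goal}) is a limit of pairs of type $h$. Lemma \ref{lem3}(iii) applies.

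\vskip4mm
{\bf 4.2.2.} {\it Proof of {\rm (\ref{goal})} when there is no Gaussian part.}
\vs

Let $r^\e_q$ be the continuous resolvent density for the exponent $\Psi(\th)+\e\th^2$. By 4.2.1 and Lemma \ref{lem3}(iii) it is enough to find $\e_k\to0$ such that $r^{\e_k}_q\to r_q$ pointwise for every $q$.

Let $\nu$ be the L\'evy measure, and put $K(R)=\int_{-R}^R\th^2|1+\Psi(\th)|^{-2}d\th$. We have $\re\Psi(\th)\geq\frac13\th^2\int_{|\th z|\leq1}z^2\nu(dz)$, so by Fubini's theorem
$$\int z^2K(1/|z|)\,\nu(dz)\leq3\int\frac{\re\Psi}{|1+\Psi|^2}\,d\th<\infty.$$
On the other hand $\int_{|z|<1}|z|\,\nu(dz)=\infty$. Hence $K(R_k)/R_k\to0$ for some sequence $R_k\to\infty$. Put $\e_k=(R_kK(R_k))^{-1/2}$. Since $|q+\Psi+\e\th^2|^2\geq|q+\Psi|^2+\e^2\th^4$,
$$0\leq\re\frac1{q+\Psi+\e_k\th^2}\leq\re\frac1{q+\Psi}+\frac{\e_k\th^2}{|q+\Psi|^2+\e_k^2\th^4}.$$
Split the integral of the last term at $|\th|=R_k$. It is at most
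$$C_q\,\e_kK(R_k)+\frac2{\e_kR_k}=(C_q+2)\sqrt{K(R_k)/R_k}\ \longrightarrow\ 0.$$
Therefore $\re(q+\Psi+\e_k\th^2)^{-1}\to\re(q+\Psi)^{-1}$ in $L^1$. By (\ref{four}), $r^{\e_k}_q(y)+r^{\e_k}_q(-y)$ converges uniformly to $r_q(y)+r_q(-y)$.

Each $r=r^{\e_k}_q$ satisfies $r\leq r(0)$ and, by the strong Markov property, $r(z+y)\geq r(z)r(y)/r(0)$. These imply
$$|r(z+y)-r(z)|\leq2r(0)-r(y)-r(-y).$$
So the functions $r^{\e_k}_q$ are uniformly bounded and equicontinuous. The measures $r^{\e_k}_q(y)dy$ converge weakly to $r_q(y)dy$, and pointwise convergence follows.

\vskip4mm
{\bf 4.2.3.} {\it Case {\rm (c)} of {\bf P3}.}
\vs

After multiplying $X$ by a constant we may take $\delta=-1$. Then $X_t<0$ for small $t>0$, and $\ZZ(X)$ is a renewal process. Its law is determined by
$$V(q)=E\sum_{t:X_t=0}e^{-qt}=\frac1{1-\ell_q(0)}.$$
By {\bf P3}(c) and the strong Markov property, $r_q:=V(q)\ell_q$ is a bounded density of the $q$-resolvent.

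We claim that $\ell_q$ is right-continuous. Fix $y$. The hitting times of all $y'$ in a small interval $[y,y_1]$ are bounded below by a single a.s.\ positive random variable $T$. (For $y=0$ this uses the sign of the drift.) Let ${\bf e}$ be an independent exponential time. On $[y,y_1]$ the function $\ell_q(y')$ differs by at most $P[T\leq{\bf e}]$ from $E[e^{-q{\bf e}}\ell_q(y'-X_{\bf e})]$. The latter is continuous in $y'$, being the convolution of a bounded and an integrable function. Letting the rate of ${\bf e}$ tend to infinity proves the claim.

Let $r^\e_q$ be as in 4.2.2 and put $z(\th)=(q+\Psi(\th))/\th$. Plancherel's theorem and the substitution $\eta=\e\th$ give, with $z=z(\eta/\e)$,
\begin{align*}
r^\e_q(y)-\int_0^\infty e^{-t}r_q(y+\e t)\,dt
&=\frac1{2\pi}\int\Big(\frac{e^{-i\th y}}{q+\Psi+\e\th^2}-\frac{e^{-i\th y}}{(q+\Psi)(1+i\e\th)}\Big)d\th\\
&=\frac1{2\pi}\int\frac{iz-1}{z(z+\eta)(1+i\eta)}\,e^{-i\eta y/\e}\,d\eta.
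\end{align*}
Here $|z|$ is bounded away from zero, $|z+\eta|^2\geq|z|^2+\eta^2$, and $z\to i$ as $\e\to0$ for each $\eta\neq0$. So the last fraction converges in $L^1$ to $2/(1+\eta^2)$. The right side thus tends to $1$ if $y=0$, and to $0$ otherwise by the Riemann--Lebesgue lemma. Using the claim we obtain
$$r^\e_q(0)\to V(q)\ell_q(0)+1=V(q),\qquad r^\e_q(y)\to V(q)\ell_q(y)\quad(y\neq0).$$

By 4.2.1 and Lemma \ref{lem3} there is a branching mechanism with $V=\Phi'$ and $\ell_q(-x)=Ee^{-\xi_x\Phi(q)}$ for $x\neq0$. Since $V(\infty)=1$, the process $Y^\psi$ has bounded variation and drift $-1$. Its resolvent density at $-y<0$ is therefore its own function $V$ multiplied by $e^{-y\Phi(q)}$. Comparison with {\bf P2} shows that this function is $\Phi'$ as well. Hence $\ZZ(X)$ and $\ZZ(Y^\psi)$ have the same law, and we conclude as in case (b). This completes the proof of Theorem \ref{thm3}. \qed

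\subsection{Occupation times}

{\it Proof of Theorem \ref{thm4}}(i). Let $0=T_0<T_1<\cdots$ be the zeros of $S$. Put $c_N=v(1/N)$ and $f_N(q)=c_N/v(q/N)$. By recurrence $c_N\to\infty$, and by concavity $c_N/N\leq\tilde\Phi(1/N)\to0$.

The function $1/v(q)=1+q-E(1+q)^{1-T_1}$ is positive, increasing and concave. Hence $1\wedge q\leq f_N(q)\leq1\vee q$, and along a subsequence $f_N$ converges locally uniformly on $(0,\infty)$. By Lemmas \ref{lem4} and \ref{lem3} the limit is some $f_\psi$, and $f_\psi(1)=1$.

It remains to show that $f_N\to f_\psi$ implies the convergence of $\La_N$. Put $\zeta^N_l=T_{\lfloor c_Nl\rfloor}/N$. Then
$$Ee^{-q\zeta^N_l}=\big(1-1/G(e^{-q/N})\big)^{\lfloor c_Nl\rfloor}\ \longrightarrow\ e^{-lf_\psi(q)}.$$
The increments are independent, so the finite dimensional laws of $\zeta^N$ converge to those of $\zeta$, with values taken in $[0,\infty]$.

Let first $A=\{0\}$, and let $\varphi$ be a smooth function with compact support in $[0,\infty)$. Then $\int\varphi\,d\La_N=\int_0^\infty\varphi(\zeta^N_l)\,dl$. The total variation of the integrand is at most that of $\varphi$, so Riemann sums approximate the integral uniformly in $N$. Since $\zeta_l\to\infty$, the integrand vanishes for all $l\geq l_0$ with probability close to one when $l_0$ and $N$ are large. Thus $\int\varphi\,d\La_N$ converges in law to $\int\varphi\,d\La^\psi$, which proves the assertion for $A=\{0\}$.

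For general $A$, the numbers of visits to $A$ during the intervals $[T_j,T_{j+1})$ are i.i.d. Their mean is $|A|$, because counting measure is invariant. By the law of large numbers, the distribution functions of $\La_N$ for $A$ and for $\{0\}$ differ by a quantity that tends to zero in probability, uniformly on bounded intervals. \qed

\vs
{\it Proof of Theorem \ref{thm4}}(ii). We imitate Doeblin's construction of a universal law \cite[Section XVII.9]{F}. Put $e(y)=e^{-y}-1+y$. Consider the non-zero measures on $(0,\infty)$ that consist of finitely many atoms with rational positions and masses. List them as $\Pi_1,\Pi_2,\ldots$, each infinitely often, and put $\psi_j(\la)=\int e(\la r)\Pi_j(dr)$. Every branching mechanism is the pointwise limit of a subsequence of $(\psi_j)$. For the linear and quadratic terms this uses that $e(\la r)/r\to\la$ as $r\to\infty$ and $e(\la r)/r^2\to\la^2/2$ as $r\to0$.

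Let $C_j=1+\int(1+r+r^2)\Pi_j(dr)$, so that $\psi_j(\la)\leq C_j(\la\wedge\la^2)$. Put $b_0=1$. Choose perfect squares $b_j$ such that $b_jr\in\Z$ for every atom $r$ of $\Pi_j$ and
$$b_j/b_{j-1}\geq16^j(C_1+\cdots+C_j)^2.$$
For integers $x\geq1$ let $p(x)=\sum_jb_j^{-3/2}\Pi_j(\{x/b_j\})$. Put $p(-1)=\sum_{x\geq1}xp(x)$, which is at most $1/3$, and give the remaining mass to $0$. The walk with step law $p$ is irreducible, left-continuous and has mean zero. So it is recurrent and is its own companion. Moreover
$$b_k^{3/2}\tilde\psi(\la/b_k)-\psi_k(\la)=b_k^{3/2}p(-1)e(-\la/b_k)+\sum_{j\neq k}(b_k/b_j)^{3/2}\psi_j(\la b_j/b_k).$$
The first term on the right is $O(b_k^{-1/2})$. The terms with $j<k$ add up to at most $4^{-k}\la^2$, and those with $j>k$ to at most $4^{-k}\la$.

Let $f_\psi(1)=1$, and take a subsequence along which $\psi_k\to\psi$. With $N=b_k^{3/2}$ we get $N\tilde\psi(\la/b_k)\to\psi(\la)$, and so $b_k\tilde\Phi(q/N)\to\Phi(q)$. These functions are concave, so their derivatives converge: $(b_k/N)v(q/N)\to\Phi'(q)$. Hence $f_N\to f_\psi$, and the proof of (i) applies. \qed

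\subsection{Case of regular variation}

{\it Proof of Theorem \ref{thm5}}(i). We use Karamata's theorems and the monotone density theorem \cite[Sections 1.5--1.7]{BGT}. Condition (\ref{DK}) says that $v=\tilde\Phi'$ is regularly varying at $0$ with index $1/\a-1$. This is equivalent to regular variation of $\tilde\psi$ with index $\a$, and hence to regular variation of $\tilde\psi'$ with index $\a-1$.

By convexity $\tilde\psi(\la)\leq\la\tilde\psi'(\la)$, so $\tilde\psi'\sim\tilde\psi'-\tilde\psi$ at $0$. Also $\tilde\psi'(0+)=-E\tilde S_1$. Thus (\ref{DK}) holds if and only if $E\tilde S_1=0$ and the Laplace transform (\ref{cm}) is regularly varying with index $\a-2$. When the mean is zero, the latter says that $E[\tilde S_1^2;\tilde S_1\leq x]$ is regularly varying with index $2-\a$. For a variable bounded below, this is the criterion for attraction to a stable law of index $\a$ \cite[Section XVII.5]{F}. \qed

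\vs
{\it Proof of Theorem \ref{thm5}}(ii). Put $b_N=1/\tilde\Phi(1/N)$. By regular variation, $N\tilde\psi(\la/b_N)\to\la^\a$ and
\begin{equation}\label{rv}
\la_N(q):=-b_N\log w(e^{-q/N})\to q^{1/\a},\qquad\frac{b_N}NG(e^{-q/N})\to\frac1\a q^{1/\a-1}.
\end{equation}
In particular $Ee^{-\la\tilde S_N/b_N}\to e^{\la^\a}$ for $\la\geq0$, so $\tilde S_N/b_N$ converges to the law with density $\mathfrak p_1$.

The variable $\tilde S_1+1$ has an atom at $0$. If it were confined to $r\Z$, then $u_n$ would vanish unless $r$ divides $n$. Its span is therefore one. Let $n/N\to t>0$. Gnedenko's local limit theorem gives
\begin{equation}\label{llt}
\sup_k\big|b_NP[\tilde S_n=-k]-\mathfrak p_t(-k/b_N)\big|\to0.
\end{equation}
We also have
\begin{equation}\label{tail}
b_NP[\tilde S_n=-k]\leq Ce^{-k/b_N}\qquad(k\geq0).
\end{equation}
To see this, split the $n$ steps into two halves. If $\tilde S_n=-k$, one half has sum at most $-k/2$. This has probability at most $e^{-k/b_N}(1+\tilde\psi(2/b_N))^n\leq Ce^{-k/b_N}$. By the local limit theorem the other half takes any prescribed value with probability at most $C/b_N$.

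Let $c_k$ be the constants of Theorem \ref{thm2} for $A_N,x_N,y_N$, and put $m_N=\gamma_Nb_N^{-1}\sum_kkc_k\,\delta_{k/b_N}$. Then
\begin{equation}\label{rep}
a_N(n)=\int b_NP[\tilde S_n=-b_Ny]\,m_N(dy).
\end{equation}
Since $\sum_ns^nP[\tilde S_n=-k]=w(s)^kG(s)$, the Laplace transform $\hat m_N$ of $m_N$ satisfies
$$\frac1N\sum_{n\geq1}e^{-qn/N}a_N(n)=\frac{b_N}NG(e^{-q/N})\,\hat m_N(\la_N(q)).$$
By (\ref{rv}) and the hypothesis, $\hat m_N(\la_N(q))\to\a q^{1-1/\a}\hat a(q)$ for each $q>0$.

The functions $\hat m_N$ are decreasing and convex. They are therefore locally bounded and locally equicontinuous on $(0,\infty)$, and they converge pointwise there. By the continuity theorem \cite[Section XIII.1]{F} the limit is the transform $\hat m$ of a measure $m$ on $[0,\infty)$, and $e^{-y/2}m_N(dy)\to e^{-y/2}m(dy)$ weakly.

Now (\ref{llt}), (\ref{tail}) and (\ref{rep}) give $a_N(n)\to a(t)$ whenever $n/N\to t>0$. This is the asserted locally uniform convergence. By {\bf P2} the Laplace transform of $a$ is $\a^{-1}q^{1/\a-1}\hat m(q^{1/\a})=\hat a(q)$. \qed

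\section{Appendix}

Let $1<\a<2$. We show that {\it there is a walk on $\Z$ with $u_n\sim cn^{-1/\a}$, $c>0$, such that no subsequence of $S_n$, however centred and scaled, converges to a non-degenerate stable law.} We first construct a non-stable L\'evy process whose density at $0$ is that of a stable process. The device of integrating along the curve on which the exponent is real is borrowed from Kwa\'snicki \cite{Kw}.

\vs
(A) {\it The exponent.} Let $\e>0$ be small and put $Z(y)=y+\log(1+i\e\sin y)$. By the contraction principle, for $|\im z|<2$ the equation $Z(y)=z$ has a unique solution $y(z)$ with $|y-z|\leq1$. The function $y(z)-z$ is holomorphic, $2\pi$-periodic and $O(\e)$. Put
$$M(z)=e^{\a(y(z)-z)}=(1+i\e\sin y(z))^{-\a}.$$
For $\th>0$ define $\Psi(\th)=\th^\a M(\log\th)$ and $\Psi(-\th)=\overline{\Psi(\th)}$. We have $M(0)=1$ and $\re M(\pi/2)=1-\frac12\a(\a+1)\e^2+O(\e^3)$. So $\re M$ is not constant on $\R$.

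On $\R$ write $\re M=\sum_k\beta_ke^{ikz}$ and $\im M=\sum_k\beta'_ke^{ikz}$. By holomorphy, $\beta_k-\1(k=0)$ and $\beta'_k$ are $O(\e e^{-|k|})$. Put $s_k=\a+ik$. For $\th>0$,
\begin{align*}
\int_0^\infty\frac{1-\cos\th r}{r^{1+s_k}}\,dr&=B_k\th^{s_k},&B_k&=-\Gamma(-s_k)\cos(\pi s_k/2),\\
\int_0^\infty\frac{\th r-\sin\th r}{r^{1+s_k}}\,dr&=B'_k\th^{s_k},&B'_k&=\Gamma(-s_k)\sin(\pi s_k/2).
\end{align*}
These constants are non-zero, and by Stirling's formula their reciprocals grow at most polynomially in $k$. Hence
$$\nu(\pm r)=\frac12\sum_k\Big(\frac{\beta_k}{B_k}\pm\frac{\beta'_k}{B'_k}\Big)r^{-1-s_k}=\frac{1+O(\e)}{2B_0}\,r^{-1-\a}\qquad(r>0)$$
is real and positive, and $\Psi(\th)=\int(1-e^{i\th r}+i\th r)\nu(r)\,dr$. Thus $\Psi$ is the exponent of a L\'evy process $X$.

\vs
(B) {\it The density at the origin.} The density of $X_t$ at $0$ is
$$\frac1\pi\,\re\int_{-\infty}^\infty\exp\big(-te^{\a z}M(z)\big)\,e^z\,dz.$$
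The integrand is holomorphic in the strip $|\im z|\leq1/2$ and decays at both of its ends. So the contour may be moved to $Z(\R)$. At $z=Z(y)$ with $y$ real we have $e^{\a z}M(z)=e^{\a y}$ and $\re e^z=e^y$. The density therefore equals
$$\frac1\pi\int_{-\infty}^\infty\exp(-te^{\a y})\,e^y\,dy=\frac{\Gamma(1+1/\a)}\pi\,t^{-1/\a}.$$

\vs
(C) {\it The walk.} Let $S_1=\lfloor X_1+U\rfloor$, with $U$ independent of $X$ and uniform on $[0,1]$. This variable takes every integer value with positive probability. Since $E[S_1|X_1]=X_1$ and $|S_1-X_1|\leq1$, its characteristic function satisfies $\phi(\th)=e^{-\Psi(\th)}+O(\th^2)$. In particular $|\phi(\th)|\leq e^{-c'|\th|^\a}$ on $[-\pi,\pi]$ for some $c'>0$, and
$$\phi(n^{-1/\a}\th)^n-\exp\big(-n\Psi(n^{-1/\a}\th)\big)\to0.$$
Fourier inversion, dominated convergence and (B) give $n^{1/\a}u_n\to\Gamma(1+1/\a)/\pi$.

Suppose that $(S_{n_k}-a_k)/b_k$ converges to a non-degenerate stable law of index $\a'$. Then $b_k\to\infty$, and $-n_k\log|\phi(\th/b_k)|$ converges to a positive multiple of $\th^{\a'}$ for $\th>0$. Pass to a subsequence along which $\log b_k\to z_0$ modulo $2\pi$. Since $-\log|\phi(\th)|\sim\th^\a\,\re M(\log\th)$ as $\th\downarrow0$, the function $\th^{\a-\a'}\re M(\log\th-z_0)$ must be constant. This is impossible, because $\re M$ is positive, periodic and not constant. \qed

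\end{document}
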